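\documentclass[12pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[capitalise, nameinlink]{cleveref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\mem}{\mathrm{mem}}
\newcommand{\braket}[2]{\langle #1, #2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the rank query complexity of matroid intersection}
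\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M_1$ and $M_2$ be matroids on the same $n$ elements, and let $r$ be the largest size of a set that is independent in both. We show that a randomized algorithm can find a common independent set of size $r$ with $n^{1+o(1)} r^{4/9}$ rank queries.

Chakrabarty et al.\ \cite{CLSSW19} solve this problem with $O(n\sqrt{r}\log n)$ rank queries, and Blikstad et al.\ \cite{BBMN21} conjectured that the resulting bound of $\tilde O(n^{3/2})$ is tight when $r=\Omega(n)$. Our bound is at most $n^{13/9+o(1)}$, so the conjecture is false for rank queries. We also show that a common independent set of size at least $(1-\varepsilon)r$ can be found with $n^{1+o(1)}\varepsilon^{-4/5}$ rank queries, which improves the dependence on $\varepsilon$ in the known bound of $O(n\varepsilon^{-1}\log n)$.

These are bounds on the number of queries only. The algorithms come from the minimax theorem and are not claimed to run in polynomial time. Their analysis combines a randomized uncrossing argument with an inequality for bounded martingales.
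\end{abstract}

\newpage

\section{Introduction}
Let $M_1$ and $M_2$ be two matroids on a ground set $V$ of size $n$. The \emph{matroid intersection} problem is to find a largest subset of $V$ that is independent in both. We write $r$ for the size of such a set. Edmonds \cite{Edm70} gave a min-max formula for $r$, and the problem has since become a basic tool of combinatorial optimization. Bipartite matching, arborescences and the packing of spanning trees are all special cases.

A general matroid has no short description, so an algorithm accesses it through an oracle. An \emph{independence query} asks whether a set $S \subseteq V$ is independent. A \emph{rank query} asks for the size of a largest independent subset of $S$. The question of how many queries are needed goes back to Welsh \cite{Wel76}. Rank queries have an additional motivation. By Edmonds' formula, $r$ is the minimum of the submodular function $S \mapsto \rk_1(S)+\rk_2(V\setminus S)$, and two rank queries evaluate this function. Matroid intersection is therefore a central test case for the query complexity of submodular function minimization.

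Cunningham \cite{Cun86} solved the problem with $O(nr^{3/2})$ independence queries, and Lee, Sidford, and Wong \cite{LSW15} with $\tilde O(nr)$ rank queries. Chakrabarty, Lee, Sidford, Singla, and Wong \cite{CLSSW19} and Nguy\~{\^e}n \cite{Ngu19} then observed that the exchange graph can be explored by binary search. With this idea \cite{CLSSW19} obtain an exact algorithm making $O(n\sqrt{r}\log n)$ rank queries and a $(1-\varepsilon)$-approximation making $O(n\varepsilon^{-1}\log n)$ rank queries.

Much of the later work has brought other models closer to these two bounds. For independence queries, Blikstad, van den Brand, Mukhopadhyay, and Nanongkai \cite{BBMN21} gave the first subquadratic exact algorithm, and Blikstad \cite{Bli21} improved it to $\tilde O(nr^{3/4})$. The approximation algorithms of Quanrud \cite{Qua24} and of Blikstad and Tu \cite{BT25} have leading term $\tilde O(n/\varepsilon)$. The bound $\tilde O(n\sqrt r)$ has been matched with a dynamic rank oracle \cite{BMNT23}. Very recently Huang and Kobayashi \cite{HK26} extended the bound $O(n\varepsilon^{-1}\log n)$ to the weighted problem. We know of no published improvement to either of the rank query bounds of \cite{CLSSW19}.

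The published lower bounds are much smaller. Deterministic algorithms need $(\log_2 3)n-o(n)$ independence queries by a result of Harvey \cite{Har08}, which was improved to $\Omega(n\log n)$ in \cite{BMNT23}. Blikstad et al.\ \cite[Section~6]{BBMN21} list closing this gap as a major open problem. They conjecture that for $r=\Omega(n)$ the tight bound is $\tilde O(n\sqrt n)$, for both kinds of query. We disprove the conjecture for rank queries.

\begin{theorem}[Exact Bound]
\label{thm:exact}
There is a randomized algorithm that, with probability at least $1-1/n$, finds a largest common independent set of two matroids on $n$ elements using $n^{1+o(1)}r^{4/9}$ rank queries.
\end{theorem}

This is polynomially smaller than $n\sqrt r$ whenever $r \ge n^{\Omega(1)}$. The factor $\sqrt r$ in earlier work arises by balancing an approximation of cost about $n/\varepsilon$ against $\varepsilon r$ further augmentations, each of cost about $n$. Our gain is in the first of these two terms.

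\begin{theorem}[Approximate Bound]
\label{thm:approx}
For every $0<\varepsilon<1$ there is a randomized algorithm that, with probability at least $1-1/n$, finds a common independent set of size at least $(1-\varepsilon)r$ using $n^{1+o(1)}\varepsilon^{-4/5}$ rank queries.
\end{theorem}

In both theorems the factor $n^{o(1)}$ is $2^{O(\sqrt{\log n\log\log n})}$. Computation between queries is free in this model, and we make full use of that freedom.

\subsection{Techniques}
By truncation we may assume that both matroids have rank $r$ and share a base. For a base $B_1$ of $M_1$ and a base $B_2$ of $M_2$, call $z=\1_{B_1}-\1_{B_2}$ their \emph{mismatch}. We want a pair of bases whose mismatch has small $\ell_1$ norm.

It is enough to find a \emph{mixture} of pairs whose average mismatch is small. We show that such a mixture can be rounded to a single pair with essentially no loss (Lemma~\ref{lem:round}). Bases are merged two at a time, as in the swap rounding of Chekuri, Vondr\'ak, and Zenklusen \cite{CVZ10}. The direction of each swap is chosen by a parity rule modeled on Euler partitions of bipartite graphs \cite{Gab76}.

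To build the mixture we pass, by the minimax principle \cite{Yao77}, to an input drawn from a known prior. Proving upper bounds through the posterior in this way is familiar from bandit problems \cite{RV16,BDKP15}. We perturb the dual of the problem with exponential noise, in the manner of Kalai and Vempala \cite{KV05}, and always query near the minimizer of its posterior expectation. At the minimizer the expected subgradient almost vanishes, and this subgradient is an expected mismatch. Moreover, the expected minimum only decreases as we learn, and its total decrease controls how much the bases change between calls. Each new pair can thus be computed from an old one at sublinear cost (Lemma~\ref{lem:source}). Updating a subgradient instead of recomputing it is an idea used for submodular minimization in \cite{CLSW17}.

We now have a cheap source of nearly unbiased pairs, but their average has sampling noise. We cancel the noise by mixing in a smaller number of \emph{corrective} pairs. Each is a greedy pair for a forecast of the set on which the final mixture will be negative. The forecast affects its own outcome, so we obtain it from a fixed point theorem, following Kakade and Foster \cite{KF08}.

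The main work is to show that few corrective pairs suffice. The forecasts follow a bounded martingale, and we must bound the correlation between its increments and the mismatches. Group the elements into cells according to past forecasts. Inside the cells the martingale can move only $n^{1+o(1)}$ in total (Proposition~\ref{prop:mart}). The proof of this uses a discrete form of Tanaka's formula for local time. Across the cells we use uncrossing: if a pair is nearly tight on each set in a family, then its mismatch is nearly balanced on the cells that the family generates (Corollary~\ref{cor:balance}). This is a one-sided version of Razborov's theorem on submodular complexity measures \cite{Raz92}, and we adapt his random splicing argument. To the extent that the level sets of the forecasts are not tight, the corrective pairs gain enough to pay for the error.

\subsection{Open Problems}
\begin{itemize}
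\item Do $n^{1+o(1)}$ rank queries suffice? We have no reason to believe that $13/9$ is the right exponent.
\item Can the bound of Theorem~\ref{thm:exact} be achieved in polynomial time, or deterministically?
\item Does the conjecture of \cite{BBMN21} also fail for independence queries? Our procedure for updating a base relies on the rank oracle.
\end{itemize}

\subsection{Organization}
\cref{sec:prelim} fixes notation and states the results that we cite. The rounding procedure is in \cref{sec:round}, and the source of nearly unbiased pairs is in \cref{sec:source}. \cref{sec:ineq} proves the uncrossing and martingale inequalities. In \cref{sec:main} we put these together to prove Theorems~\ref{thm:exact} and~\ref{thm:approx}.

\section{Preliminaries}\label{sec:prelim}
We assume throughout that $n$ is larger than a suitable constant. The notation $\tilde O$ hides powers of $\log n$, and $\log$ is to base $2$. For $x\in\R^V$ and $S\subseteq V$ we let $x(S)=\sum_{v\in S}x_v$. The indicator vector of $S$ is $\1_S$, and $\1=\1_V$. We write $\{x\ge\theta\}$ for $\{v: x_v\ge\theta\}$. The parts of a partition of $V$ are called \emph{cells}.

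\subsection{Matroids, bases, pairs}
We refer to \cite{Sch03} for the basic theory of matroids, including the greedy algorithm. We use the following exchange property.

\begin{fact}[\cite{Bru69}]
\label{fact:brualdi}
For any two bases $A,B$ of a matroid there is a bijection $\pi:A\setminus B\to B\setminus A$ such that $A-v+\pi(v)$ is a base for every $v \in A\setminus B$.
\end{fact}

An \emph{instance of rank $r$} consists of two matroids $M_1,M_2$ on $V$ that both have rank $r\ge1$ and have a common base. A \emph{pair} is a base $B_1$ of $M_1$ together with a base $B_2$ of $M_2$. Its \emph{mismatch} is $z=\1_{B_1}-\1_{B_2}$. Note that $z(V)=0$, and that $B_1\cap B_2$ is a common independent set of size $r-\|z\|_1/2$.

For an instance, define
\[
g(S)=\rk_1(S)+\rk_2(V\setminus S)-r \qquad\text{and}\qquad F(x)=\max_z\, \braket{z}{x},
\]
where $z$ ranges over the mismatches of all pairs. The function $g$ is submodular and $g(\emptyset)=g(V)=0$. By the greedy algorithm $F$ is its Lov\'asz extension \cite{Lov83}. That is, for every $x\in\R^V$ and every mismatch $z$,
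\begin{equation}
\label{eq:lovasz}
F(x)=\int_{-\infty}^{\infty}g(\{x\ge\theta\})\,d\theta
\qquad\text{and}\qquad
\braket{z}{x}=\int_{-\infty}^{\infty}z(\{x\ge\theta\})\,d\theta .
\end{equation}
The function $F$ is subadditive and positively homogeneous. It is nonnegative because there is a common base. It satisfies $F(\1_S)=g(S)$ and $F(x+\1)=F(x)$. Applying the submodularity of $g$ at every level $\theta$ gives
\begin{equation}
\label{eq:lattice}
F(x\vee y)+F(x\wedge y)\le F(x)+F(y),
\end{equation}
where $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum. We need one more fact about submodular functions.

\begin{fact}[\cite{FMV11}]
\label{fact:fmv}
If $f$ is a nonnegative submodular function on the subsets of a finite set, and $A$ is a uniformly random subset, then $\max f\le 4\,\E f(A)$.
\end{fact}

\subsection{Query model}
A query names $i\in\{1,2\}$ and $S\subseteq V$, and is answered by $\rk_i(S)$. Given a set $X$ and a list of elements, binary search over prefixes of the list finds the first element not spanned by $X$ with $O(\log n)$ queries. In particular, the greedy algorithm finds a maximum weight base of a rank $r$ matroid with $O(r\log n)$ queries.

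\begin{fact}[\cite{CLSSW19}]
\label{fact:augment}
Given a common independent set that is not a largest one, a larger common independent set can be found with $O(n\log n)$ rank queries.
\end{fact}

There are finitely many instances on $V$. A \emph{prior} is a distribution over instances of rank $r$ that is known to the algorithm. The \emph{history} of a run consists of the algorithm's random choices and the answers it has received. Conditioned on a history, the instance is distributed as the prior restricted to the instances that agree with these answers. We call this distribution the \emph{posterior}. It does not depend on the probabilities with which the algorithm made its choices.

\section{Rounding a mixture of pairs}\label{sec:round}
In this section we reduce our task to finding a good mixture. The \emph{variation} of a list of pairs $(B_1^1,B_2^1),\dots,(B_1^q,B_2^q)$ is $\sum_{j<q}\big(|B_1^j\triangle B_1^{j+1}|+|B_2^j\triangle B_2^{j+1}|\big)$.

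\begin{lemma}
\label{lem:round}
Suppose we are given a list of at most $4n$ pairs with variation $W$, and a convex combination $\bar z$ of their mismatches. With $O(W\log^2 n)$ queries we can find a pair whose mismatch has $\ell_1$ norm at most $\|\bar z\|_1+1$.
\end{lemma}

\begin{proof}
Let $p=\lceil\log(4n^2)\rceil$, and round the coefficients to multiples of $2^{-p}$ that still sum to one. This moves $\bar z$ by at most $1$ in $\ell_1$ norm. Repeating pairs in place, we may assume that the list has length $2^p$ and that the coefficients are equal. The variation does not increase. We show how to halve the list without increasing the norm of its average mismatch.

View the list as two lists of bases, one for each matroid. In each of them, couple the first base with the second, the third with the fourth, and so on. A \emph{conflict} at $v$ is a couple in which exactly one base contains $v$. Let $e(v)$ be the number of bases of the first list that contain $v$, minus that number for the second list. Then $e(v)$ has the same parity as the number of conflicts at $v$.

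Consider a conflict $\{A,B\}$ with $v\in A\setminus B$. We can \emph{resolve} it in either of two ways.
\begin{enumerate}
\item Find $u\in B\setminus A$ not spanned by $A-v$, and replace $A$ by $A-v+u$.
\item Order $B$ with the elements of $A\cap B$ first, and let $u$ be the last element of the shortest prefix that spans $v$. As $(A\cap B)+v$ is independent, $u\in B\setminus A$. Replace $B$ by $B+v-u$.
\end{enumerate}
Either way uses $O(\log n)$ queries, removes one conflict at $v$ and one at $u$, and creates none. It changes $e(v)$ by $\pm1$ and $e(u)$ by the opposite amount. The two ways give opposite signs, so we may choose the sign at $v$.

As long as some $e(v)$ is odd, resolve a conflict at $v$ so that $|e(v)|$ decreases. This does not increase $\|e\|_1$, and it ends at a vector $e^0$ with even entries. We then resolve the remaining conflicts while keeping $e-e^0$ equal to $0$ or to some $\1_{\{a\}}-\1_{\{b\}}$. In the first case we resolve any conflict. In the second case $e(a)$ is odd, so there is a conflict at $a$, and we resolve it so that $e(a)$ decreases. When no conflict remains $e$ is even, and hence $e=e^0$. Every couple now consists of two equal bases. Keeping one of the two halves both $e$ and the length of the list.

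At every stage, each base stands for a block of consecutive bases of the original list. It agrees with them on every element on which they all agree. A conflict at $v$ therefore implies that the membership of $v$ changes somewhere inside the two blocks being merged. So each of the $p$ halvings begins with at most $W$ conflicts.
\end{proof}

\section{A cheap source of nearly unbiased pairs}\label{sec:source}
Fix an integer $k\ge1$ with $k^{9/2}\le r$. Our goal is a mismatch of norm about $r/k^{5/2}$, using about $nk^2$ queries. We set
\begin{equation}
\label{eq:params}
K=\lceil n/r\rceil\, k,\qquad T=Kk,\qquad N=Tk,\qquad \mu=k^{-5/2},\qquad \delta=\mu/k,\qquad D=10\,\mu r\ln n .
\end{equation}
These parameters satisfy
\begin{equation}
\label{eq:relations}
\max\{1/\delta,\ r\delta/\mu,\ n/K\}\le r/k,\qquad Nr/k=Tr=K\mu r/\delta\le 2nk^2,\qquad N\le2n,\qquad D\ge1 .
\end{equation}
In this section we produce $N$ nearly unbiased pairs at an average cost of $\tilde O(r/k)$ queries each.

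\subsection{Critical elements}
Consider one matroid of rank $r$, and let $\opt(w)$ be the maximum weight of a base under $w\in\R^V$. If the entries of $w$ are distinct, the base attaining it is unique, and we denote it by $G(w)$.

\begin{definition}
An element $v\in G(w)$ is \emph{critical} if there is a $u\notin G(w)$ such that $G(w)-v+u$ is a base and $w_u\ge w_v-\delta$. The number of critical elements is $\crit(w)$.
\end{definition}

The next two lemmas show that a base with few critical elements changes little and is cheap to update.

\begin{lemma}
\label{lem:flips}
If each of $w,w'$ has distinct entries, then
\[
\tfrac12|G(w)\triangle G(w')|\le \crit(w)+\crit(w')+\frac{\opt(w)+\opt(w')-2\,\opt((w+w')/2)}{\delta}.
\]
\end{lemma}

\begin{proof}
Let $B$ be a maximum weight base for $(w+w')/2$, and apply Fact~\ref{fact:brualdi} to $G(w)$ and $B$. The differences $w_v-w_{\pi(v)}$ are nonnegative, sum to $\opt(w)-w(B)$, and exceed $\delta$ unless $v$ is critical. Hence $|G(w)\setminus B|\le\crit(w)+(\opt(w)-w(B))/\delta$. Now add the same inequality for $w'$.
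\end{proof}

\begin{lemma}
\label{lem:update}
Let $w$ have distinct entries of absolute value $O(\log n)$. Given any set $A \subseteq V$, we can find $G(w)$ with $\tilde O\big(1/\delta+\crit(w)+|A\triangle G(w)|\big)$ queries.
\end{lemma}

\begin{proof}
Sort $V$ by decreasing weight and cut it into $\tilde O(1/\delta)$ intervals, on each of which $w$ varies by at most $\delta$. For an interval $Q$, consider the minor obtained by contracting the elements before $Q$ and deleting those after $Q$. Its maximum weight base is $G(w)\cap Q$. If an element of this base is not a coloop of the minor, then it can be exchanged with another element of $Q$, and so it is critical.

A set $X\subseteq Q$ consists of coloops if and only if deleting it lowers the rank of the minor by $|X|$. By repeated bisection we can therefore find all coloops in $A\cap Q$. This takes $O(1)$ queries, plus $O(\log n)$ for each element of $A\cap Q$ that is not a coloop. Such an element is critical or lies in $A\setminus G(w)$. Coloops belong to every base, so we obtain $G(w)\cap Q$ by extending the coloops we found greedily. Each added element costs $O(\log n)$ queries, and it is critical or lies in $G(w)\setminus A$.
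\end{proof}

Let $\Gamma$ be the set of points of $[0,1]^V$ whose coordinates are multiples of $n^{-10}$. Let $\xi=(\xi^1,\dots,\xi^K)$ be a tuple of nonnegative vectors in $\R^V$. We use the weights $\xi^j+y$ in $M_1$ and the weights $\xi^j-y$ in $M_2$, and indicate the matroid by a subscript.

\begin{definition}
An instance is \emph{good} for $\xi$ if all entries of $\xi$ are at most $5\mu\ln n$, and for every $y\in\Gamma$ each vector $\xi^j\pm y$ has distinct entries and
\[
\frac1K\sum_{j=1}^K\big(\crit_1(\xi^j+y)+\crit_2(\xi^j-y)\big)\le \frac{40\, r\log n}{k}.
\]
\end{definition}

\begin{lemma}
\label{lem:good}
Let the entries of $\xi$ be independent exponential random variables of mean $\mu$. Any fixed instance is good for $\xi$ with probability $1-O(1/n)$.
\end{lemma}

\begin{proof}
There are at most $2n^2$ entries, and each exceeds $5\mu\ln n$ with probability $n^{-5}$. Ties have probability zero. It remains to count critical elements. Fix $y\in\Gamma$ and consider $M_1$, the case of $M_2$ being the same.

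Let $w=\xi^j+y$, let $X$ be an independent set, and condition on the weights outside $X$. These determine the heaviest base $B$ that contains $X$. For $v\in X$ let $\tau_v$ be the largest weight of an element $u\notin B$ for which $B-v+u$ is a base, or $-\infty$ if there is none. A base has maximum weight exactly when no single exchange improves it. Thus $X\subseteq G(w)$ if and only if $w_v>\tau_v$ for all $v\in X$. In that case $G(w)=B$, and $v\in X$ is critical if and only if $w_v\le\tau_v+\delta$. The exponential distribution satisfies $\Pr[w_v\le\tau_v+\delta\mid w_v>\tau_v]\le\delta/\mu$. By independence,
\[
\Pr[\text{all elements of $X$ are critical}]\le(\delta/\mu)^{|X|}\,\Pr[X\subseteq G(w)].
\]

Multiply these inequalities over $j$, and sum over all tuples $(X_1,\dots,X_K)$ of total size $s$. The $K$ bases have $Kr$ elements in total. Hence the probability that at least $s$ of these elements are critical is at most
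\[
\binom{Kr}{s}\Big(\frac{\delta}{\mu}\Big)^s\le\Big(\frac{eKr}{ks}\Big)^s .
\]
For $s=\lceil 20Kr\log n/k\rceil$ this is at most $2^{-s}\le n^{-20n}$. A union bound over the two matroids and the $(n^{10}+1)^n$ points of $\Gamma$ completes the proof.
\end{proof}

\subsection{Following the posterior minimizer}
Fix $\xi$ and a prior that is supported on instances good for $\xi$. Define the convex function
\[
\Phi(y)=\frac1K\sum_{j=1}^K\big(\opt_1(\xi^j+y)+\opt_2(\xi^j-y)\big).
\]
For $y\in\Gamma$, the \emph{$j$th pair at $y$} is $(G_1(\xi^j+y),G_2(\xi^j-y))$. Let $\bar z(y)$ be the average mismatch of these $K$ pairs. It is a subgradient of $\Phi$ at $y$. The common base shows that $\Phi\ge0$, and the noise contributes between $0$ and $D$ to the weight of any pair. Therefore
\begin{equation}
\label{eq:phi}
\Phi(0)\le D\qquad\text{and}\qquad\braket{\bar z(y)}{y}\ge\Phi(y)-D\ge-D .
\end{equation}

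\begin{lemma}
\label{lem:plan}
For any posterior let $\bar\Phi=\E\,\Phi$ and $b(y)=\E\,\bar z(y)$, and let $\phi$ be the minimum of $\bar\Phi$ over $[0,1]^V$. There is a distribution $\pi$ on $\{y\in\Gamma:\bar\Phi(y)\le\phi+2n^{-4}\}$ such that $\E_{y\sim\pi}\braket{b(y)}{x}\ge-2D$ for all $x\in[0,1]^V$.
\end{lemma}

\begin{proof}
By the minimax theorem it suffices to find, for each $x$, one point $y$ of this set with $\braket{b(y)}{x}\ge-2D$. Let $y^*$ attain $\phi$, and let $y\in\Gamma$ be within $\ell_\infty$ distance $n^{-10}$ of $y^*+n^{-5}(x-y^*)$. Then $\|y-y^*\|_\infty\le2n^{-5}$. As $b(y)$ is a subgradient of $\bar\Phi$ at $y$ and $\|b(y)\|_1\le n$, we have
\[
0\le\bar\Phi(y)-\phi\le\braket{b(y)}{y-y^*}\le2n^{-4}.
\]
So $y$ lies in the set. The same inequalities give $\braket{b(y)}{x-y^*}\ge-n^{-4}$. Together with \eqref{eq:phi} this yields $\braket{b(y)}{x}\ge\braket{b(y)}{y}-3n^{-4}\ge-2D$.
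\end{proof}

We can now describe the \emph{source}. It is called $N$ times, and other queries may be made between the calls. On the $i$th call it draws $y_i$ from the distribution of Lemma~\ref{lem:plan} for the current posterior. It then draws $j$ uniformly from $\{1,\dots,K\}$ and returns the $j$th pair at $y_i$.

The calls numbered $1,K+1,2K+1,\dots$ are \emph{checkpoints}. At a checkpoint the source computes and stores all $K$ pairs at $y_i$. At any other call it computes only the pair that it returns. The first call uses the greedy algorithm. Every later computation of a $j$th pair uses Lemma~\ref{lem:update}, starting from the $j$th pair of the previous checkpoint.

\begin{lemma}
\label{lem:source}
The source has the following properties.
\begin{enumerate}
\item If $b$ is the expected mismatch of a returned pair, conditioned on the history before the call, then $\braket{b}{x}\ge-2D$ for all $x\in[0,1]^V$.
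\item The expected number of queries over all $N$ calls is $\tilde O(nk^2)$.
\item The returned pairs can be listed so that their expected variation is $\tilde O(nk^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is Lemma~\ref{lem:plan}. For the others, let $\phi_i$ be the expectation of the value $\phi$ just before call $i$. The posterior means of $\Phi$ form a martingale, and taking a minimum is concave. Hence $D\ge\phi_1\ge\dots\ge\phi_N\ge0$.

Let $i>1$ and let $s<i$ be the previous checkpoint. Given the history before call $i$, the midpoint $(y_s+y_i)/2$ is independent of the instance. Thus
\[
\E\big[\Phi(y_s)+\Phi(y_i)-2\Phi((y_s+y_i)/2)\big]\le(\phi_s+\phi_i+4n^{-4})-2\phi_i=\phi_s-\phi_i+4n^{-4}.
\]
Consider the update of the $j$th pair from $y_s$ to $y_i$. We apply Lemmas~\ref{lem:flips} and~\ref{lem:update} in both matroids, and use \eqref{eq:relations} and the goodness of the instance. In expectation and on average over $j$, both the number of elements that change and the number of queries are
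\[
\tilde O\big(r/k+(\phi_s-\phi_i)/\delta\big).
\]
From one checkpoint up to and including the next there are at most $2K$ updates. In all there are at most $2N$. The differences $\phi_s-\phi_i$ telescope, so the total, including the first call, is
\[
\tilde O\big(Kr+Nr/k+KD/\delta\big)=\tilde O(nk^2).
\]
Finally, list the returned pairs by the index $j$, and in order of time for equal $j$. By the triangle inequality through the stored pairs, the variation is at most $4Kr$ plus twice the total number of elements changed in updates.
\end{proof}

\section{Two inequalities for partitions}\label{sec:ineq}
The two results of this section do not involve queries. The first controls a mismatch across the cells of a partition. The second controls a martingale inside the cells.

\subsection{Random uncrossing}
The partition \emph{generated} by a family $\Scal$ of subsets of $V$ puts two elements in the same cell when no set of $\Scal$ separates them. We allow $\Scal$ to contain repeated sets.

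\begin{lemma}
\label{lem:uncross}
Let $u=\sum_{S\in\Scal}\1_S$, and let $A$ be a uniformly random union of cells of the partition generated by $\Scal$. Then $\E\,F(u+\1_A)\le\sum_{S\in\Scal}g(S)$.
\end{lemma}

\begin{proof}
We use induction on $|\Scal|$. If $\Scal$ is empty then $A\in\{\emptyset,V\}$ and both sides are zero. Suppose that the claim holds for $\Scal$, and add a set $S$. Let $A,A'$ be independent random unions of the old cells. Each of
\[
A_1=(A\cap S)\cup(A'\setminus S)\qquad\text{and}\qquad A_2=(A'\cap S)\cup(A\setminus S)
\]
is a uniformly random union of the new cells. Put $x=u+\1_A+2\cdot\1_S$ and $y=u+\1_{A'}+\1$. Then $x\ge y$ on $S$ and $x\le y$ outside $S$, so
\[
x\vee y=u+\1_S+\1_{A_1}+\1\qquad\text{and}\qquad x\wedge y=u+\1_S+\1_{A_2}.
\]
By \eqref{eq:lattice} and subadditivity,
\[
F(u+\1_S+\1_{A_1})+F(u+\1_S+\1_{A_2})\le F(u+\1_A)+F(u+\1_{A'})+2g(S).
\]
Taking expectations completes the inductive step.
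\end{proof}

\begin{corollary}
\label{cor:balance}
Let $\Pi$ be the orthogonal projection onto the vectors that are constant on every cell of the partition generated by $\Scal$. Every mismatch $z$ satisfies
\[
\|\Pi z\|_2^2\le2\sum_{S\in\Scal}\big(4g(S)-z(S)\big).
\]
\end{corollary}

\begin{proof}
Let $A$ be the union of the cells $C$ with $z(C)>0$. Since $|z(C)|\le|C|$ and $z(V)=0$,
\[
\|\Pi z\|_2^2=\sum_C \frac{z(C)^2}{|C|}\le\sum_C|z(C)|=2z(A)\le2F(u+\1_A)-2\braket{z}{u}.
\]
As a function of the set of cells that make up $A$, the value $F(u+\1_A)$ is nonnegative and, by \eqref{eq:lattice}, submodular. Fact~\ref{fact:fmv} and Lemma~\ref{lem:uncross} bound it by $4\sum_{S\in\Scal}g(S)$.
\end{proof}

\subsection{Movement of a martingale inside cells}
For $\ell>0$ let $h_\ell$ be the Huber function, given by $h_\ell(d)=d^2/(2\ell)$ if $|d|\le\ell$ and $h_\ell(d)=|d|-\ell/2$ otherwise. It is convex, at most $|d|$, and nonincreasing in $\ell$. It satisfies $h_\ell(d+d')\le2h_\ell(d)+2h_\ell(d')$ and
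\begin{equation}
\label{eq:fenchel}
ad\le h_\ell(d)+\ell a^2/2\qquad\text{whenever } |a|\le1 .
\end{equation}
The second derivative of $h_{5\ell}$ is $1/(5\ell)$ on $(-5\ell,5\ell)$. It follows that
\begin{equation}
\label{eq:curve}
h_{5\ell}(x+d)\ge h_{5\ell}(x)+h_{5\ell}'(x)\,d+\tfrac15h_\ell(d)\qquad\text{whenever } |x|\le4\ell .
\end{equation}

For $y\in\R^V$, a set $C$ and a partition $\Qcal$, define
\[
\sigma_\ell(y;C)=\min_{c\in\R}\sum_{v\in C}h_\ell(y_v-c)\qquad\text{and}\qquad\sigma_\ell(y;\Qcal)=\sum_{C\in\Qcal}\sigma_\ell(y;C).
\]
This measures how far $y$ is from being constant on cells. Averaging over the choices $c=y_u$ gives the first inequality below, and the bound on $h_\ell(d+d')$ gives the second:
\begin{equation}
\label{eq:pairs}
\sigma_\ell(y;C)\le\frac1{|C|}\sum_{u,v\in C}h_\ell(y_u-y_v)\le4\,\sigma_\ell(y;C).
\end{equation}

We first treat partitions that only get finer.

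\begin{lemma}
\label{lem:refine}
Let $y^0,\dots,y^q$ be a martingale in $\R^V$. Let $\Qcal_0,\dots,\Qcal_{q-1}$ be partitions adapted to the same filtration, each refining the previous one. Suppose that $y^t$ varies by at most $4\ell$ on every cell of $\Qcal_t$. Then
\[
\sum_{t<q}\E\,\sigma_\ell(y^{t+1}-y^t;\Qcal_t)\le40\lceil\log n\rceil\;\E\,\sigma_\ell(y^q;\Qcal_0).
\]
\end{lemma}

\begin{proof}
For $u,v\in V$ write $y^t_{uv}=y^t_u-y^t_v$. Expand $h_{5\ell}(y^t_{uv})$ one step at a time, starting from a time $\tau$. Use \eqref{eq:curve} when $|y^t_{uv}|\le4\ell$, and convexity otherwise. The linear terms have mean zero. Writing $\E_\tau$ for the conditional expectation at time $\tau$, we get
\begin{equation}
\label{eq:tanaka}
\E_\tau\sum_{\tau\le t<q:\ |y^t_{uv}|\le4\ell}h_\ell(y^{t+1}_{uv}-y^t_{uv})\le5\,\E_\tau\, h_{5\ell}(y^q_{uv})\le5\,\E_\tau\, h_\ell(y^q_{uv}).
\end{equation}

Cells of size one contribute nothing. Fix $1\le i\le\lceil\log n\rceil$ and consider the cells with size in $(2^{i-1},2^i]$. Call such a cell $A\in\Qcal_\tau$ a \emph{root} if $\tau=0$, or if the cell of $\Qcal_{\tau-1}$ containing it has size more than $2^i$. Whether $A$ is a root is known at time $\tau$. Every cell in our size range descends from a root $A$. At each time $t\ge\tau$, at most one cell of this range lies in $A$, and it has size more than $|A|/2$. By \eqref{eq:pairs} and \eqref{eq:tanaka}, the conditional expectation of the total contribution of these cells is at most
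\[
\frac{10}{|A|}\sum_{u,v\in A}\E_\tau\, h_\ell(y^q_{uv})\le40\,\E_\tau\,\sigma_\ell(y^q;A).
\]
The roots are disjoint subsets of cells of $\Qcal_0$, so $\sum_A\sigma_\ell(y^q;A)\le\sigma_\ell(y^q;\Qcal_0)$. Now sum over $i$.
\end{proof}

The bound of Corollary~\ref{cor:balance} grows with the number of generating sets, so we cannot afford to refine forever. We instead remember a small set of past times. Let $H=\lceil2^{\sqrt{\log n\log\log n}}\rceil$, and let $J$ be the least positive integer with $H^J\ge T$. Given an \emph{offset} $o\in\{0,\dots,H^J-1\}$, call an integer a \emph{$j$-time} if it is congruent to $o$ modulo $H^j$.

\begin{definition}
For $0\le t<T$, the set $\mem(t)$ consists of those $s\in\{0,\dots,t\}$ for which there is a $0\le j<J$ such that $s$ is a $j$-time and $(s,t]$ contains no $(j+1)$-time.
\end{definition}

We always have $t\in\mem(t)$. If $j$ witnesses that $s\in\mem(t)$, then $H^{j+1}\ge t-s+1$. For a uniformly random offset this gives
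\begin{equation}
\label{eq:mem}
\Pr[s\in\mem(t)]\le\sum_{j\ge 0:\ H^{j+1}\ge t-s+1}H^{-j}\le\frac{2H}{t-s+1}.
\end{equation}

\begin{proposition}
\label{prop:mart}
Fix an offset and $\ell>0$. Let $m_0,\dots,m_T$ be a martingale in $[0,1]^V$, and let $\Pcal_0,\dots,\Pcal_{T-1}$ be adapted partitions such that $m_t$ varies by at most $2\ell$ on every cell of $\Pcal_t$. Let $\Qcal_t$ be the common refinement of the $\Pcal_s$ with $s\in\mem(t)$. Then
\[
\sum_{t<T}\E\,\sigma_\ell(m_{t+1}-m_t;\Qcal_t)\le\kappa_0\, n,\qquad\text{where }\kappa_0=(80\lceil\log n\rceil)^J=2^{O(\sqrt{\log n\log\log n})}.
\]
\end{proposition}

\begin{proof}
Put $m_t=m_T$ for $t>T$. For $0\le j\le J$ let
\[
A_j=\sum_{t}\E\,\sigma_\ell(m_{t+H^j}-m_t;\Qcal_t),
\]
where the sum is over the $j$-times in $[0,T)$. We want to bound $A_0$. The sum $A_J$ has at most one term, so $A_J\le n$. It is therefore enough to show that $A_j\le40\lceil\log n\rceil(A_{j+1}+n)$ for $j<J$.

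Split the $j$-times in $[0,T)$ into blocks, starting a new block at every $(j+1)$-time. We claim that $\mem(t)\subseteq\mem(t')$ when $t<t'$ lie in the same block. Let $j'$ witness that $s\in\mem(t)$. If $j'\ge j$, then $(t,t']$ contains no $(j'+1)$-time, so $j'$ also witnesses that $s\in\mem(t')$. If $j'<j$, then $t$ is a $(j'+1)$-time. This forces $s=t$, and then $j$ witnesses that $s\in\mem(t')$. Thus the partitions $\Qcal_t$ only get finer within a block.

Consider a block that starts at a $(j+1)$-time $b$. For every $t$ in the block, both $b$ and $t$ belong to $\mem(t)$. Hence $m_t-m_b$ varies by at most $4\ell$ on the cells of $\Qcal_t$. Apply Lemma~\ref{lem:refine} to the martingale $m_t-m_b$, sampled at the $j$-times. It bounds the contribution of the block by $40\lceil\log n\rceil\,\E\,\sigma_\ell(m_{b+H^{j+1}}-m_b;\Qcal_b)$, and this expectation is a term of $A_{j+1}$.

Only the first block can fail to start at a $(j+1)$-time. For that block we apply Lemma~\ref{lem:refine} to $m_t$ itself, and obtain the bound $40\lceil\log n\rceil\, n$.
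\end{proof}

\section{The query complexity is at most $n^{1+o(1)}r^{4/9}$}\label{sec:main}
We keep the parameters \eqref{eq:params}. In the first two subsections we fix $\xi$ and a prior supported on good instances. The last subsection removes the prior.

\subsection{The algorithm}
Let $\Lambda=\sum_{\tau=1}^T1/\tau$ and $\alpha_\tau=1/(2\Lambda\tau)$, so that $\sum_{\tau=1}^T\alpha_\tau=1/2$. The algorithm has rounds $t=0,\dots,T-1$. Round $t$ consists of three steps.
\begin{enumerate}
\item Choose a \emph{forecast} $\hat m_t\in\Gamma$ by the rule of Lemma~\ref{lem:forecast} below. Set $\hat x_t=\hat m_t+\sum_{s<t}\alpha_{t-s}\hat x_s$.
\item With the greedy algorithm, find a pair whose mismatch $z_t$ maximizes $\braket{z_t}{\hat x_t}$. This is the \emph{corrective} pair of the round.
\item Call the source $k$ times. Let $z_{t,1},\dots,z_{t,k}$ be the mismatches of the returned pairs.
\end{enumerate}
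At the end, let
\[
Z=\sum_{t<T}\Big(z_t+\frac1{\sqrt k}\sum_{j=1}^kz_{t,j}\Big).
\]
The vector $Z/(T(1+\sqrt k))$ is a convex combination of $T+N\le4n$ mismatches. The algorithm rounds it by Lemma~\ref{lem:round} and outputs the resulting pair.

Let $Y$ be the indicator vector of $\{v:Z_v<0\}$. Since $Z(V)=0$, we have $\|Z\|_1=-2\braket{Z}{Y}$. Let $\Fcal_t$ denote the history before round $t$, and set $m_t=\E[Y\mid\Fcal_t]$. This is a martingale in $[0,1]^V$ with $m_T=Y$.

\begin{lemma}
\label{lem:forecast}
There is a randomized rule for choosing the forecasts under which $\|\hat m_t-m_t\|_\infty\le n^{-10}$ always holds.
\end{lemma}

\begin{proof}
There are finitely many histories. The posterior at a history, and hence the behavior of the source, does not depend on the rule. We may therefore define the rule by backward induction on $t$.

Fix a history before round $t$, and suppose that the rule is defined for all later rounds. For $a\in\Gamma$, let $\psi(a)$ be the expectation of $Y$ if we choose $\hat m_t=a$ and then follow the rule. For $p\in[0,1]^V$, let $a(p)$ be the random point of $\Gamma$ obtained by rounding the coordinates of $p$ up or down to the grid, independently and without bias. The map $p\mapsto\E\,\psi(a(p))$ is continuous and sends the cube to itself. By Brouwer's theorem it has a fixed point $p$. We let the rule choose $\hat m_t=a(p)$. Then $m_t=p$, and the lemma follows.
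\end{proof}

Define $\Fcal_t$-measurable vectors by
\[
\bar x_t=\sum_{s<t}\alpha_{t-s}x_s\qquad\text{and}\qquad x_t=m_t+\bar x_t .
\]
By induction, $x_t\in[0,2]^V$, $\bar x_t\in[0,1]^V$ and $\|x_t-\hat x_t\|_\infty\le2n^{-10}$. The last bound implies that the corrective pair satisfies
\begin{equation}
\label{eq:greedy}
\braket{z_t}{x_t}\ge F(x_t)-1 .
\end{equation}

\subsection{The mismatch of the mixture}
\begin{proposition}
\label{prop:main}
The algorithm satisfies $\E\|Z\|_1\le2^{O(\sqrt{\log n\log\log n})}\,n+14\,DT\sqrt k$.
\end{proposition}

\begin{proof}
Let $b_{t,j}$ be the expectation of $z_{t,j}$ conditioned on the history before that call. Put
\[
a_t=z_t+\frac1{\sqrt k}\sum_{j=1}^k(z_{t,j}-b_{t,j}),\qquad d_t=m_{t+1}-m_t,\qquad P=\sum_{t<T}\E\braket{z_t}{m_t}.
\]
We think of $P$ as the gain of the corrective pairs. As $a_t$ is $\Fcal_{t+1}$-measurable,
\[
\E\braket{a_t}{Y}=\E\braket{a_t}{m_{t+1}}=\E\braket{z_t}{m_t}+\E\braket{a_t}{d_t}.
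\]
By Lemma~\ref{lem:source} we always have $\braket{b_{t,j}}{Y}\ge-2D$. Hence
\begin{equation}
\label{eq:start}
\tfrac12\E\|Z\|_1\le2DT\sqrt k-P-\sum_{t<T}\E\braket{a_t}{d_t}.
\end{equation}
We will show that $P$ pays for almost all of the last sum.

\paragraph{Splitting by scale.} Let $L=\lceil\log n\rceil$ and $\ell_i=2^{-i}$. Choose an offset $o$ and a number $\theta\in[0,1)$ uniformly and independently of the run. They appear only in the analysis, and expectations below include them.

For $1\le i\le L$, let $\Pcal^i_s$ be generated by the nontrivial sets of the form $\{x_s\ge\theta+q\ell_i\}$ or $\{\bar x_s\ge\theta+q\ell_i\}$, where $q\in\Z$. Let $\Pcal^0_s=\{V\}$. The vector $m_s=x_s-\bar x_s$ varies by at most $2\ell_i$ on each cell of $\Pcal^i_s$. Let $\Qcal^i_t$ be the common refinement of the $\Pcal^i_s$ over $s\in\mem(t)$. Let $\Pi^i_t$ be the orthogonal projection onto the vectors that are constant on its cells, and let $\Pi^{L+1}_t$ be the identity.

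The partitions $\Qcal^i_t$ get finer as $i$ grows, and $\Pi^0_ta_t=0$ because $a_t(V)=0$. Therefore
\[
a_t=\sum_{i=0}^La^i_t,\qquad\text{where }a^i_t=(\Pi^{i+1}_t-\Pi^i_t)a_t .
\]
The vector $a^i_t$ sums to zero on each cell of $\Qcal^i_t$. It also satisfies $\|a^i_t\|_2\le\|\Pi^{i+1}_ta_t\|_2$ and $\|a^i_t\|_\infty\le2\|a_t\|_\infty$.

Set $\gamma=1/(400H\Lambda L)$, and suppose that $\|a_t\|_\infty\le1/(2\gamma)$. Subtracting a constant from $d_t$ on each cell of $\Qcal^i_t$ does not change $\braket{a^i_t}{d_t}$. So \eqref{eq:fenchel} gives
\[
-\gamma\braket{a^i_t}{d_t}\le\sigma_{\ell_i}(d_t;\Qcal^i_t)+\gamma^2\ell_{i+1}\|\Pi^{i+1}_ta_t\|_2^2 .
\]
By Azuma's inequality, $\Pr[\|a_t\|_\infty>1+\lambda]\le2ne^{-\lambda^2/8}$. Our supposition thus fails with probability at most $n^{-3}$. As $|\braket{a_t}{d_t}|\le3n^2$, the failure contributes at most $1$ to $-\E\braket{a_t}{d_t}$.

The vectors $z_{t,j}-b_{t,j}$ are martingale differences, and $\Pi^i_t$ is determined by $o$, $\theta$ and $\Fcal_t$. Hence
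\begin{equation}
\label{eq:orth}
\E\|\Pi^i_ta_t\|_2^2\le\E\|\Pi^i_tz_t\|_2^2+\frac1k\sum_{j=1}^k\E\|\Pi^i_tz_{t,j}\|_2^2 .
\end{equation}
In particular $\ell_{L+1}\E\|a_t\|_2^2\le1$. We sum over $i$ and $t$, and apply Proposition~\ref{prop:mart} for each $i$ and each value of $o$ and $\theta$. This yields
\begin{equation}
\label{eq:split}
-\sum_{t<T}\E\braket{a_t}{d_t}\le\frac{(L+1)\kappa_0n}{\gamma}+2T+\gamma\sum_{i=1}^L\sum_{t<T}\ell_i\,\E\|\Pi^i_ta_t\|_2^2 .
\end{equation}

\paragraph{The mismatch across cells.} Fix a run, a mismatch $z$ and $1\le i\le L$. The function $c(x)=4F(x)-\braket{z}{x}$ is nonnegative, subadditive and positively homogeneous. We apply Corollary~\ref{cor:balance} to the sets generating $\Qcal^i_t$, average over $\theta$ using \eqref{eq:lovasz}, and average over $o$ using \eqref{eq:mem}. The result is
\[
\ell_i\,\E_{o,\theta}\|\Pi^i_tz\|_2^2\le2\,\E_o\sum_{s\in\mem(t)}\big(c(x_s)+c(\bar x_s)\big)\le4H\sum_{s\le t}\frac{c(x_s)+c(\bar x_s)}{t-s+1}.
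\]
Now $c(\bar x_s)\le\sum_{s'<s}\alpha_{s-s'}c(x_{s'})$, and for $1\le\tau\le T$ we have
\[
\sum_{q=1}^\tau\frac{\alpha_q}{\tau-q+1}=\frac{1}{2\Lambda(\tau+1)}\sum_{q=1}^\tau\Big(\frac1q+\frac1{\tau-q+1}\Big)\le\frac1{\tau+1}.
\]
So the terms $c(\bar x_s)$ contribute no more than the terms $c(x_s)$. Define $R_t=F(x_t)+\sum_{s<t}\alpha_{t-s}F(x_s)$. Using $1/(\tau+1)\le2\Lambda\alpha_\tau$, we conclude that
\begin{equation}
\label{eq:across}
\ell_i\,\E_{o,\theta}\|\Pi^i_tz\|_2^2\le16H\Lambda\Big(c(x_t)+\sum_{s<t}\alpha_{t-s}c(x_s)\Big)=16H\Lambda\big(4R_t-\braket{z}{x_t+\bar x_t}\big).
\end{equation}

\paragraph{Paying with the corrective pairs.} By \eqref{eq:greedy},
\[
\braket{z_t}{m_t}=\braket{z_t}{x_t}-\sum_{s<t}\alpha_{t-s}\braket{z_t}{x_s}\ge F(x_t)-1-\sum_{s<t}\alpha_{t-s}F(x_s).
\]
The $\alpha_\tau$ sum to $1/2$, so $P\ge\frac12\sum_t\E F(x_t)-T$. It follows that
\[
\sum_t\E R_t\le\frac32\sum_t\E F(x_t)\le3(P+T).
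\]
Next we bound the inner product in \eqref{eq:across} for both kinds of pair. For a corrective pair, $x_t+\bar x_t=2x_t-m_t$ and \eqref{eq:greedy} give $-\braket{z_t}{x_t+\bar x_t}\le2+\braket{z_t}{m_t}$. For a pair from the source, the vector $x_t+\bar x_t$ lies in $[0,3]^V$ and is $\Fcal_t$-measurable, so Lemma~\ref{lem:source} gives $-\E\braket{z_{t,j}}{x_t+\bar x_t}\le6D$. Substituting in \eqref{eq:orth} and \eqref{eq:across}, for each $1\le i\le L$ we obtain
\[
\sum_{t<T}\ell_i\,\E\|\Pi^i_ta_t\|_2^2\le16H\Lambda\big(24(P+T)+2T+P+6DT\big)\le400H\Lambda\,(P+2DT).
\]
By the choice of $\gamma$, the last term of \eqref{eq:split} is at most $P+2DT$. When we insert \eqref{eq:split} into \eqref{eq:start}, the gain $P$ cancels, leaving
\[
\tfrac12\E\|Z\|_1\le400H\Lambda L(L+1)\kappa_0\, n+6DT\sqrt k .
\]
This proves the proposition.
\end{proof}

\subsection{Removing the prior}
\begin{corollary}
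\label{cor:worst}
There is a $\kappa=2^{O(\sqrt{\log n\log\log n})}$ with the following property. For all positive integers $k,r$ with $k^{9/2}\le r\le n$, there is a randomized algorithm that makes $\tilde O(nk^2)$ queries and, on every instance of rank $r$, finds a common independent set of size at least $r-\kappa r/k^{5/2}$ with probability at least $2/3$.
\end{corollary}

\begin{proof}
Take any prior on instances of rank $r$. By Lemma~\ref{lem:good} there is a $\xi$ for which the good instances have probability $1-O(1/n)$. Fix this $\xi$, and run the algorithm above for the prior conditioned on the instance being good.

The corrective pairs cost $O(Tr\log n)$ queries, and appending them to the list of Lemma~\ref{lem:source} adds at most $4Tr$ to its variation. By \eqref{eq:relations} and Lemmas~\ref{lem:round} and~\ref{lem:source}, the expected number of queries is $\tilde O(nk^2)$. By Lemma~\ref{lem:round} and Proposition~\ref{prop:main}, the mismatch $z$ of the output satisfies
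\[
\E\|z\|_1\le\frac{\E\|Z\|_1}{T\sqrt k}+1\le2^{O(\sqrt{\log n\log\log n})}\cdot\frac{r}{k^{5/2}}.
\]
Here we used $T\sqrt k\ge nk^{5/2}/r$ and $D=\tilde O(r/k^{5/2})$.

Stop the algorithm if it exceeds ten times its bound on the expected number of queries, or if the answers agree with no good instance in the support. By Markov's inequality, for a suitable $\kappa$ it succeeds with probability at least $2/3$ under the original prior. We can fix its random choices so that this remains true. Thus for every prior there is a deterministic algorithm with the stated query bound and success probability. There are finitely many instances and finitely many such algorithms, so the minimax principle gives the corollary.
\end{proof}

We are now ready to prove the two main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
First consider an instance of rank $r$, and apply Corollary~\ref{cor:worst} with $k=\lfloor r^{2/9}\rfloor$. With $\tilde O(nr^{4/9})$ queries it finds a common independent set of size $r-O(\kappa r^{4/9})$. By Fact~\ref{fact:augment}, another $\tilde O(\kappa nr^{4/9})$ queries turn this into a common base. We cut off each run at this number of queries, check its output with two more queries, and repeat $O(\log n)$ times. The failure probability is then at most $n^{-2}$.

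Now let $M_1,M_2$ be arbitrary. With $O(n)$ queries we find a maximal common independent set. Its size $r_0$ satisfies $r_0\le r\le2r_0$, and we may assume that $r_0\ge1$. For every $1\le\rho\le r$, the truncations of $M_1$ and $M_2$ to rank $\rho$ form an instance of rank $\rho$, and their rank functions are $\min\{\rk_i,\rho\}$. We search for $r$ in $[r_0,2r_0]$ by bisection, running the algorithm above on the truncations. A value $\rho$ is accepted when we find a common independent set of size $\rho$. No value $\rho>r$ is accepted, and with probability at least $1-1/n$ every tested value $\rho\le r$ is accepted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We use the same search, but accept $\rho$ when we find a common independent set of size at least $(1-\varepsilon)\rho$. Let $k=\lceil(\kappa/\varepsilon)^{2/5}\rceil$. If $k^{9/2}\le\rho$, we test $\rho$ with $O(\log n)$ runs of the algorithm of Corollary~\ref{cor:worst}. Otherwise $\rho^{4/9}<k^2$, and we test it with the exact algorithm. In both cases the test makes $\tilde O(\kappa nk^2)=n^{1+o(1)}\varepsilon^{-4/5}$ queries. With probability at least $1-1/n$ every tested value $\rho\le r$ is accepted. The search then ends at an accepted value that is at least $r$, and we output the set found for that value.
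\end{proof}

\begin{thebibliography}{BBMN21}

\bibitem[BBMN21]{BBMN21}
Joakim Blikstad, Jan van den Brand, Sagnik Mukhopadhyay, and Danupon Nanongkai.
\newblock Breaking the quadratic barrier for matroid intersection.
\newblock In {\em Proceedings of STOC}, 2021. arXiv:2102.05548.

\bibitem[BDKP15]{BDKP15}
S\'ebastien Bubeck, Ofer Dekel, Tomer Koren, and Yuval Peres.
\newblock Bandit convex optimization: $\sqrt{T}$ regret in one dimension.
\newblock In {\em Proceedings of COLT}, 2015.

\bibitem[Bli21]{Bli21}
Joakim Blikstad.
\newblock Breaking $O(nr)$ for matroid intersection.
\newblock In {\em Proceedings of ICALP}, 2021. arXiv:2105.05673.

\bibitem[BMNT23]{BMNT23}
Joakim Blikstad, Sagnik Mukhopadhyay, Danupon Nanongkai, and Ta-Wei Tu.
\newblock Fast algorithms via dynamic-oracle matroids.
\newblock In {\em Proceedings of STOC}, 2023. arXiv:2302.09796.

\bibitem[Bru69]{Bru69}
Richard~A. Brualdi.
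\newblock Comments on bases in dependence structures.
\newblock {\em Bull. Austral. Math. Soc.}, 1(2):161--167, 1969.

\bibitem[BT25]{BT25}
Joakim Blikstad and Ta-Wei Tu.
\newblock Efficient matroid intersection via a batch-update auction algorithm.
\newblock In {\em Proceedings of SOSA}, 2025. arXiv:2410.14901.

\bibitem[CLS$^+$19]{CLSSW19}
Deeparnab Chakrabarty, Yin~Tat Lee, Aaron Sidford, Sahil Singla, and Sam Chiu-wai Wong.
\newblock Faster matroid intersection.
\newblock In {\em Proceedings of FOCS}, 2019. arXiv:1911.10765.

\bibitem[CLSW17]{CLSW17}
Deeparnab Chakrabarty, Yin~Tat Lee, Aaron Sidford, and Sam Chiu-wai Wong.
\newblock Subquadratic submodular function minimization.
\newblock In {\em Proceedings of STOC}, 2017.

\bibitem[Cun86]{Cun86}
William~H. Cunningham.
\newblock Improved bounds for matroid partition and intersection algorithms.
\newblock {\em SIAM J. Comput.}, 15(4):948--957, 1986.

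\bibitem[CVZ10]{CVZ10}
Chandra Chekuri, Jan Vondr\'ak, and Rico Zenklusen.
\newblock Dependent randomized rounding via exchange properties of combinatorial structures.
\newblock In {\em Proceedings of FOCS}, 2010.

\bibitem[Edm70]{Edm70}
Jack Edmonds.
\newblock Submodular functions, matroids, and certain polyhedra.
\newblock In {\em Combinatorial Structures and Their Applications}, pages 69--87. Gordon and Breach, 1970.

\bibitem[FMV11]{FMV11}
Uriel Feige, Vahab~S. Mirrokni, and Jan Vondr\'ak.
\newblock Maximizing non-monotone submodular functions.
\newblock {\em SIAM J. Comput.}, 40(4):1133--1153, 2011.

\bibitem[Gab76]{Gab76}
Harold~N. Gabow.
\newblock Using Euler partitions to edge color bipartite multigraphs.
\newblock {\em Int. J. Comput. Inf. Sci.}, 5(4):345--355, 1976.

\bibitem[Har08]{Har08}
Nicholas J.~A. Harvey.
\newblock Matroid intersection, pointer chasing, and Young's seminormal representation of $S_n$.
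\newblock In {\em Proceedings of SODA}, 2008.

\bibitem[HK26]{HK26}
Chien-Chung Huang and Yusuke Kobayashi.
\newblock Auction-based algorithms for matroid intersection: Near-linear query complexity and constant-pass semi-streaming.
\newblock arXiv:2609.38685, 2026.

\bibitem[KF08]{KF08}
Sham~M. Kakade and Dean~P. Foster.
\newblock Deterministic calibration and Nash equilibrium.
\newblock {\em J. Comput. Syst. Sci.}, 74(1):115--130, 2008.

\bibitem[KV05]{KV05}
Adam Kalai and Santosh Vempala.
\newblock Efficient algorithms for online decision problems.
\newblock {\em J. Comput. Syst. Sci.}, 71(3):291--307, 2005.

\bibitem[Lov83]{Lov83}
L\'aszl\'o Lov\'asz.
\newblock Submodular functions and convexity.
\newblock In {\em Mathematical Programming: The State of the Art}, pages 235--257. Springer, 1983.

\bibitem[LSW15]{LSW15}
Yin~Tat Lee, Aaron Sidford, and Sam Chiu-wai Wong.
\newblock A faster cutting plane method and its implications for combinatorial and convex optimization.
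\newblock In {\em Proceedings of FOCS}, 2015.

\bibitem[Ngu19]{Ngu19}
Huy~L. Nguy\~{\^e}n.
\newblock A note on Cunningham's algorithm for matroid intersection.
\newblock arXiv:1904.04129, 2019.

\bibitem[Qua24]{Qua24}
Kent Quanrud.
\newblock Adaptive sparsification for matroid intersection.
\newblock In {\em Proceedings of ICALP}, 2024.

\bibitem[Raz92]{Raz92}
Alexander~A. Razborov.
\newblock On submodular complexity measures.
\newblock In {\em Boolean Function Complexity}, volume 169 of {\em London Mathematical Society Lecture Note Series}, pages 76--83. Cambridge University Press, 1992.

\bibitem[RV16]{RV16}
Daniel Russo and Benjamin Van~Roy.
\newblock An information-theoretic analysis of Thompson sampling.
\newblock {\em J. Mach. Learn. Res.}, 17(68):1--30, 2016.

\bibitem[Sch03]{Sch03}
Alexander Schrijver.
\newblock {\em Combinatorial Optimization: Polyhedra and Efficiency}.
\newblock Springer, 2003.

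\bibitem[Wel76]{Wel76}
Dominic J.~A. Welsh.
\newblock {\em Matroid Theory}.
\newblock Academic Press, 1976.

\bibitem[Yao77]{Yao77}
Andrew Chi-Chih Yao.
\newblock Probabilistic computations: Toward a unified measure of complexity.
\newblock In {\em Proceedings of FOCS}, 1977.

\end{thebibliography}

\end{document}
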